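\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}

\begin{document}

\title[Liouville handlebodies with no Stein structure]{Thick disks, fibered boundaries, and Liouville handlebodies with no Stein structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a compact $4$-manifold can be both a $2$-handlebody and a Liouville domain, and still admit no Stein or Weinstein structure at all. Our examples are obtained from the $4$-ball by attaching $2$-handles, and the conclusion holds for both orientations and for every contact structure on the boundary. The obstruction comes from disk exteriors. We prove that smooth disks in a Stein domain whose boundaries have thick contact neighborhoods can be traded for disks whose exterior is a $2$-handlebody, and we describe pairs of $2$-handles whose cocores are thick for every tight contact structure. We then construct a Liouville domain with fibered boundary for which such a trade is ruled out by an argument of Casson-Gordon type.
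\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

In real dimension $2n>4$, Eliashberg's existence theorem says exactly which compact manifolds are Stein domains: those which are almost complex and are built from handles of index at most $n$ \cite{El90,CE}. In dimension four one must also control the framings of the $2$-handles \cite{Go}, and it is difficult to decide whether a given manifold has some handle decomposition with the right framings. This article gives a new obstruction, which is able to tell Stein domains from Liouville domains.

\subsection{Stein structures on $2$-handlebodies}
A \emph{$2$-handlebody} is a compact connected orientable $4$-manifold built from handles of index at most $2$. A \emph{Liouville domain} is a compact manifold with a $1$-form $\lambda$ such that $d\lambda$ is symplectic and the vector field $Z$ defined by $\iota_Zd\lambda=\lambda$ points out of the boundary. A manifold admits the structure of a Stein domain if and only if it admits that of a Weinstein domain \cite{CE}. In dimension four it is then both a $2$-handlebody and a Liouville domain. Neither property suffices alone.
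\begin{enumerate}
\item A $2$-handlebody may violate the adjunction inequality \cite{LM}, or have a boundary with no fillable contact structure \cite{Lis}. These obstructions exclude Liouville structures as well.
\item A Liouville domain may have disconnected boundary, by work of McDuff, Geiges, and Mitsumatsu \cite{Mc91,Ge,Mit}. Bowden \cite{Bow} used such domains to find contact manifolds which have Liouville fillings but no Stein fillings. All of these domains have $H_3\neq0$, so they are not $2$-handlebodies.
\end{enumerate}
This leaves the following question.

\begin{question}\label{q:main}
If a $2$-handlebody admits the structure of a Liouville domain, does it admit the structure of a Stein domain?
\end{question}

\noindent The analogous question has a positive answer in every higher dimension, by Eliashberg's theorem. A version in which the Stein structure is required to induce the given contact structure on the boundary appears in the problem list \cite{K3}. We answer both versions in the negative.

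\begin{mainthm}[A Liouville handlebody with no Stein structure]\label{thm:main}
There are infinitely many compact smooth $4$-manifolds $W$ such that
\begin{enumerate}
\item $W$ is obtained from $B^4$ by attaching $2$-handles;
\item $W$ admits the structure of a Liouville domain;
\item $W$ does not admit the structure of a Stein or Weinstein domain, with either orientation.
\end{enumerate}
\end{mainthm}

\begin{remark}
One can also ask whether a given Liouville form on a manifold of half-dimensional homotopy type can be deformed to a Weinstein form; see \cite{BC} and the recent candidates for counterexamples in \cite{Hoz}. The Liouville forms in Theorem \ref{thm:main} cannot be so deformed, but the theorem asserts much more. It concerns the smooth manifold $W$, and excludes Stein structures which bear no relation to our symplectic form or to its contact boundary.
\end{remark}

\subsection{Disk exteriors in Stein domains}
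Our starting point is the recent work of Breen, Roy, and Wang \cite{BRW} on Lagrangian disks in Weinstein domains. Their idea is to replace such a disk by a pseudoholomorphic curve adapted to an almost Stein structure, so that its exterior again has the topology of a Stein domain. We use this idea in the contrapositive: if some disks in $W$ cannot be replaced by disks whose exterior is a $2$-handlebody, then $W$ should not be Stein. Since the Stein structure is hypothetical, our disks are only smooth, and we cannot quote the results of \cite{BRW}. What takes the place of the Lagrangian condition is a condition on the boundary.

\begin{definition}\label{def:thick}
Let $W$ be a $4$-manifold with a contact structure on $\partial W$. Disjoint properly embedded smooth disks $D_1,\dots,D_m\subset W$ are \textbf{thick} if their boundaries have disjoint tubular neighborhoods, each contactomorphic to
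\[
\big(S^1_\theta\times\{r\le 3/2\},\ \ker(d\theta+r\,d\phi')\big)
\]
in such a way that the curves $\phi'=\mathrm{const}$ give the framing induced by the disk. Here $(\sqrt r,\phi')$ are polar coordinates on $\R^2$.
\end{definition}

\begin{mainthm}[Exteriors of thick disks]\label{thm:thick}
Let $D_1,\dots,D_m$ be thick disks in a $4$-dimensional Stein domain $W$. Then there are disjoint properly embedded disks $D_1',\dots,D_m'\subset W$ whose exterior is a $2$-handlebody, such that $D_i'$ has the same framed boundary as $D_i$ and $[D_i'-D_i]=0$ in $H_2(W;\Z)$.
\end{mainthm}

\noindent The proof closes the disks up to $(-1)$-spheres, using handles of the kind introduced by Gay \cite{Gay}, and then applies Taubes's theorem. For related uses of symplectic disks in the study of surgeries, see Mark-Tosun \cite{MT}.

Thickness depends on the contact structure, which we do not know. In \S\ref{sec:cable} we remove this dependence. If $2$-handles are attached along a knot and its $(2,1)$-cable, with framings satisfying an arithmetic condition, then their cocores are thick for \emph{every} tight contact structure.

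\subsection{A Liouville domain with fibered boundary}
It remains to find a Liouville domain which is close to being a $2$-handlebody, but cannot be replaced by one.

\begin{mainthm}\label{thm:X}
There is a $4$-dimensional Liouville domain $X$ with $\chi(X)=0$ and the following properties.
\begin{enumerate}
\item The boundary $Y=\partial X$ fibers over $S^1$, with a connected fiber $\Sigma$ which is null-homologous in $X$.
\item There is a knot $K\subset Y$ such that attaching a $2$-handle to $X$ along $K$, with any framing, gives a $2$-handlebody.
\item $Y$ does not bound a $2$-handlebody of Euler characteristic $0$ in which $\Sigma$ is null-homologous.
\end{enumerate}
\end{mainthm}

\noindent Part (3) is purely topological. It is modeled on the Casson-Gordon theorem on fibered ribbon knots \cite{CG}, and on the study of compressions of surface automorphisms in \cite{Bon,CL,Miy}; see also \cite{AR}.

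\subsection*{Organization}
We collect background in \S\ref{sec:background} and prove Theorem \ref{thm:thick} in \S\ref{sec:thick}. Cabled pairs of handles are treated in \S\ref{sec:cable}. The domain $X$ is built in \S\ref{sec:X}, and the proof of Theorem \ref{thm:X} is completed in \S\ref{sec:monodromy}. These two sections do not depend on the earlier ones. In \S\ref{sec:proof} we prove Theorem \ref{thm:main} and pose some questions.

\section{Almost Stein structures, exceptional spheres, and convex tori}\label{sec:background}

\subsection{Almost Stein structures}
A function $f$ on an almost complex $4$-manifold is \textbf{$J$-convex} if $\lambda=-df\circ J$ satisfies $d\lambda(v,Jv)>0$ for all $v\ne0$. A Stein domain is a compact complex manifold with a $J$-convex function whose maximal level set is regular and equal to the boundary. Neither of the next two lemmas requires $J$ to be integrable.

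\begin{lemma}\label{lem:J}
Let $d\lambda$ be symplectic, with Liouville field $Z$, and let $f$ satisfy $df(Z)>0$. The $d\lambda$-compatible almost complex structures $J$ with $\lambda=-df\circ J$ are the sections of a bundle with contractible fibers.
\end{lemma}

\begin{proof}
Let $\xi=\ker\lambda\cap\ker df$, and let $R$ be the Reeb field of $\lambda$ on the level sets of $f$. The symplectic complement of $\xi$ is spanned by $Z$ and $R$. A compatible $J$ satisfies $\lambda=-df\circ J$ if and only if $J\xi=\xi$ and $JZ=df(Z)R$. So the only choice is a compatible complex structure on $\xi$.
\end{proof}

\begin{lemma}\label{lem:exterior}
Let $f$ be a $J$-convex function on a compact connected $4$-manifold $W$ which has $\partial W$ as its regular maximal level set. Let $S\subset W$ be a properly embedded $J$-holomorphic curve, transverse to $\partial W$. Then $W\setminus\nu(S)$ is a $2$-handlebody.
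\end{lemma}

\begin{proof}
After a $C^2$-small perturbation, $f$ and $f|_S$ are Morse and $f$ has no critical points on $S$. At a critical point of either function, $d\lambda(v,Jv)$ is the sum of the values of the Hessian on $v$ and on $Jv$. So the Hessian is not negative definite on any complex line. Hence $f$ has indices at most $2$, and $f|_S$ has indices at most $1$. A critical point of $f$ of index $k$ contributes a $k$-handle to the exterior, and one of $f|_S$ contributes a $(k+1)$-handle \cite[\S6.2]{GS}.
\end{proof}

\subsection{Exceptional spheres}
We use the following two results.

\begin{theorem}[\cite{El04,Et}]\label{thm:cap}
A weak symplectic filling $W$ of a contact $3$-manifold embeds symplectically in a closed symplectic $4$-manifold $\overline W$. One can arrange that $b^+(\overline W)>1$ and that $H_2(W;\Z)\to H_2(\overline W;\Z)$ is injective.
\end{theorem}

\noindent For the second sentence, attach Weinstein $2$-handles to make the boundary an integer homology sphere, as in \cite{Et}. Then take the boundary sum with the Milnor fiber of $x^2+y^3+z^7$, which has $b^+=2$, before capping.

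\begin{theorem}[\cite{Ta,Li,Mc90}]\label{thm:taubes}
Let $(\overline W,\omega)$ be a closed symplectic $4$-manifold with $b^+>1$. Let $E$ be the class of a smoothly embedded sphere with $E\cdot E=-1$ and $\omega(E)>0$. Then $E$ is represented by an embedded symplectic sphere. Consequently $c_1(E)=1$, and for every compatible $J$ the class $E$ is represented by a connected stable $J$-holomorphic curve of genus zero.
\end{theorem}

\subsection{Convex tori}
On the boundary of a neighborhood of a framed knot, the \emph{slope} of $a$ meridians plus $b$ longitudes is $a/b$. Two slopes $a/b$ and $a'/b'$, in lowest terms, have \emph{distance} $|ab'-a'b|$. We say that a solid torus in a contact manifold \emph{has slope $s$} if its boundary is convex with two dividing curves of slope $s$. Every framed knot is isotopic to the core of a solid torus of slope $-l$ for all large integers $l$, namely the standard neighborhood of a Legendrian approximation. The following facts about tight contact manifolds are due to Honda \cite{Hon}.

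\begin{enumerate}
\item[(C1)] Let $V_1,V_2$ be disjoint solid tori of slopes $s_1,s_2$, joined by an annulus in their complement with boundary slopes $r_i>s_i$. Let $k_i$ be the distance between $r_i$ and $s_i$. If $k_1>k_2$, then after a small isotopy $V_1$ can be enlarged, within a neighborhood of the annulus and away from $V_2$, to an isotopic solid torus whose slope is the largest number in $(s_1,r_1]$ at distance $1$ from $s_1$. This is the imbalance principle followed by a bypass attachment \cite[Proposition 3.17 and Lemma 3.15]{Hon}.
\item[(C2)] A solid torus of slope $0$ contains an isotopic one of slope $-1/2$ \cite[Proposition 4.16]{Hon}. A solid torus of slope $-1/2$ carries exactly two tight contact structures \cite[Theorem 2.3]{Hon}. They are given by $\pm(d\theta+r\,d\phi')$ on a small perturbation of $\{r\le2\}$. In particular, it contains a neighborhood as in Definition \ref{def:thick}.
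\end{enumerate}

\section{Exteriors of thick disks}\label{sec:thick}

In this section we prove Theorem \ref{thm:thick}. Let $(\widehat W,\lambda)$ be the Liouville completion of the Stein domain $W$, and put $\omega=d\lambda$.

\subsection{Closing up the disks}
Substituting $\phi=\phi'+\theta$ turns the form of Definition \ref{def:thick} into $(1-r)\,d\theta+r\,d\phi$. The curves $\phi=\mathrm{const}$ have framing $-1$ relative to the disk. The complement of the skeleton in $\widehat W$ is the symplectization of $\partial W$, so it contains disjoint $Z$-invariant subsets
\[
U_i=\{(p,\theta,\rho,\phi)\mid \rho\ge0,\ p\ge-\rho/3,\ (p,\rho)\ne(0,0)\},\qquad \lambda=p\,d\theta+\rho\,d\phi .
\]
Here the angles have period $2\pi$, and the $\phi$-circle is collapsed where $\rho=0$. Fix a positive function $h$ on the symplectization with $dh(Z)=h$, such that $h=(\rho-p)/2$ on the part of each $U_i$ where $|p|\le\rho/3$. Extend $h$ by zero over the skeleton.

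For small $\epsilon>0$, let $\Omega$ be obtained from $\widehat W$ by deleting the set $\{p\ge\epsilon\}$ from each $U_i$. We take $\epsilon$ so small that $p\le\rho/3$ at all points of $U_i\cap\Omega$ with $h\ge1/2$. On $U_i\cap\Omega$ we have Darboux coordinates
\[
z_1=\sqrt{2(\epsilon-p)}\,e^{-i\theta},\qquad z_2=\sqrt{2\rho}\,e^{i\phi}.
\]
Adding the planes $\Delta_i=\{z_1=0\}$ to $\Omega$ gives a symplectic manifold $\Omega^+$, the symplectic cut \cite{Le}. Let $W^+\subset\Omega^+$ be the closure of $\Omega\cap\{h\le2\}$.

Smoothly, $W^+$ is $W$ with a $2$-handle attached along each $\partial D_i$ with framing $-1$, and the cocores are the disks $\Delta_i\cap W^+$. The disks $D_i$ and the cores form disjoint smooth spheres, which we may place in $\{h<1\}$. We orient them so that their classes $E_i$ satisfy
\[
E_i\cdot E_j=-\delta_{ij},\qquad E_i\cdot\Delta_j=\delta_{ij}.
\]
Since $\omega=d\lambda$ away from the $\Delta_i$, Stokes' theorem gives
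\begin{equation}\label{eq:area}
\omega(B)=2\pi\epsilon\sum_i B\cdot\Delta_i\qquad\text{for all }B\in H_2(W^+;\Z).
\end{equation}

\subsection{An almost Stein structure on $\Omega$}

\begin{lemma}\label{lem:model}
There is a constant $c>0$ such that for all small $\epsilon$ there are an $\omega$-compatible almost complex structure $J$ on $\Omega^+$ and an exhausting function $f$ on $\Omega$ with the following properties.
\begin{enumerate}
\item $\lambda=-df\circ J$ on $\Omega$. In particular, $f$ is $J$-convex.
\item Near $\Delta_i$, $J$ is the standard structure in the coordinates $(z_1,z_2)$, and up to a constant $f=\frac14(|z_1|^2+|z_2|^2)-\epsilon\log|z_1|$.
\item $W^+$ is a weak filling of a contact structure on its boundary.
\item If $(W^+,\omega,J)$ is embedded in a closed symplectic manifold with a compatible almost complex structure, then every nonconstant closed holomorphic curve meeting the hypersurface $\{h=1\}$ has area at least $c$.
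\end{enumerate}
\end{lemma}

\begin{proof}
On $U_i\cap\Omega$, the function in (2) is, up to a constant,
\[
\psi=\tfrac12(\rho-p)-\tfrac\epsilon2\log(\epsilon-p).
\]
It satisfies $\lambda=-d\psi\circ i$ and $d\psi(Z)=\rho/2+p^2/(2(\epsilon-p))>0$. Choose a cutoff $\chi:\R\to[0,1]$ which vanishes near $(-\infty,-1/3]$ and equals $1$ on $[-1/6,\infty)$. Define
\[
f_{\mathrm{out}}=h-\tfrac\epsilon2\,\chi(p/\rho)\log(\epsilon-p)\ \text{ on }\{h\ge1/2\},\qquad f_{\mathrm{out}}=\psi\ \text{ on }\{p\ge\epsilon/2\},
\]
where the logarithmic term is omitted outside the $U_i$. The two formulas agree on the overlap. On $\{h\ge1/2\}$ we have $df_{\mathrm{out}}(Z)\ge h-\epsilon/2>0$.

Write $h'=\max(h,p/\epsilon)$ on the $U_i$, and $h'=h$ elsewhere. Then $f_{\mathrm{out}}$ is defined on $\{h'\ge1/2\}$. The backward Liouville flow carries $W$ to a domain $W'\subset\{h'<1/2\}$, which is Stein with Liouville form $\lambda$. Extend its $J$-convex function to a function $f_{\mathrm{in}}$ with $df_{\mathrm{in}}(Z)>0$ outside $W'$. Let $\beta$ be a smooth function, nondecreasing along $Z$, which is $0$ near $\{h'\le1/2\}$ and $1$ near $\{h'\ge3/4\}$. For a large constant $C$, the function
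\[
f=(1-\beta)(f_{\mathrm{in}}-C)+\beta f_{\mathrm{out}}
\]
is exhausting on $\Omega$ and has $df(Z)>0$ outside $W'$. By Lemma \ref{lem:J} there is a compatible $J$ satisfying (1), which is the Stein structure on $W'$ and is standard on the sets $\{h'\ge3/4,\ p\ge-\rho/7\}$. It extends over the $\Delta_i$, and (2) holds.

The shell $\{3/4\le h\le2\}\subset W^+$ is the union of two overlapping regions. The first is $\{p\ge-\rho/7\}$. There the structure is that of flat $\C^2$, and the levels of $h$ are round spheres. The second is the complement of $\{p>-\rho/9\}$. It is a compact subset of $\widehat W$ independent of $\epsilon$, on which $f\to h$ in $C^\infty$ as $\epsilon\to0$. We choose $J$ to converge in $C^\infty$ there as well.

For small $\epsilon$ it follows that $h$ is $J$-convex on the shell. The complex tangencies to $\partial W^+$ then form a contact structure on which $\omega$ is positive, which proves (3). It also follows that the points of $\{h=1\}$ are centers of balls of a fixed radius with uniformly bounded geometry. So (4) follows from the monotonicity lemma.
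\end{proof}

\subsection{Proof of Theorem \ref{thm:thick}}
Fix a small $\epsilon$ with $2\pi\epsilon<c$. Embed $W^+$ in a closed manifold $\overline W$ as in Theorem \ref{thm:cap}, and extend $J$ compatibly. By \eqref{eq:area} we have $\omega(E_i)=2\pi\epsilon$, so Theorem \ref{thm:taubes} gives a connected stable curve $S_i$ in the class $E_i$.

By Lemma \ref{lem:model}(4), $S_i$ misses $\{h=1\}$. It cannot lie on the outer side of this hypersurface, because $E_i$ is represented on the inner side and $E_i\cdot E_i\ne0$. Hence $S_i\subset W^+$. Since $H_2(W^+)$ injects into $H_2(\overline W)$, it represents $E_i$ in $H_2(W^+)$.

Each nonconstant component of $S_i$ has positive area, so by \eqref{eq:area} it has positive intersection number with $\bigcup_j\Delta_j$. The total intersection number is $1$. Thus $S_i$ is a single simple sphere. By positivity of intersections it meets $\Delta_i$ once, transversely, and misses the other $\Delta_j$. It is embedded by the adjunction formula. The spheres $S_i$ are pairwise disjoint because $E_i\cdot E_j=0$ for $i\neq j$.

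For large $t$, the Liouville flow identifies $\{f\le t\}\subset\Omega$ with $W$. By Lemma \ref{lem:model}(2), $D_i'=S_i\cap\{f\le t\}$ is the complement in $S_i$ of a small disk around $S_i\cap\Delta_i$, and it is transverse to $\{f=t\}$. The small disk is a graph over the $z_1$-axis, so it is isotopic to the core of the $i$th handle. After an isotopy we therefore have $\partial D_i'=\partial D_i$, and $S_i$ is the union of $D_i'$ and the core.

The framings of $D_i$ and $D_i'$ agree because both spheres have square $-1$. The class $[D_i'-D_i]$ vanishes in $H_2(W^+)$, and hence in its subgroup $H_2(W)$. Finally, the exterior of the $D_i'$ is a $2$-handlebody by Lemma \ref{lem:exterior}. \qed

\section{Cabled pairs of handles}\label{sec:cable}

\begin{definition}\label{def:pair}
Let $K$ be a framed knot in the boundary of an oriented $4$-manifold, with meridian $\mu$ and longitude $\ell$, and let $d\ge3$ be odd. Let $C$ be a curve in the class $\mu+2\ell$ on a small torus around $K$. The \textbf{cabled pair of order $d$} along $K$ consists of two $2$-handles. One is attached along $K$ with framing $-(5d-1)/2$. The other is attached along $C$ with framing $-3d$ relative to the torus.
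\end{definition}

The proof of the next proposition is a thickening argument of the kind used by Etnyre and Honda \cite{EH}. The framings are chosen so that the process cannot stop early.

\begin{proposition}\label{prop:cable}
Let $W$ be obtained from a compact oriented $4$-manifold by attaching cabled pairs along the components of a link. For either orientation of $W$, and for any tight positive contact structure on $\partial W$, the cocores of these handles are thick after an isotopy.
\end{proposition}

\begin{proof}
Frame the belt circles by the cocores, and surround them by disjoint solid tori of negative integer slopes. We enlarge these tori one pair at a time. Let $V_1$ and $V_2$ be the tori belonging to the handles along $K$ and $C$. The radial annulus from $\partial\nu(K)$ to $\partial\nu(C)$ joins $V_1$ to $V_2$ in the complement of all the solid tori. Such an annulus persists under enlargements, since these are smooth isotopies.

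If a handle is attached along a knot with meridian $\mu$ and framing curve $\ell_0$, then its belt circle has meridian $\ell_0$ and longitude $-\mu$. The annulus has boundary $2\ell_0+5d\mu$ on $\partial\nu(K)$, and $\ell_0+3d\mu$ on $\partial\nu(C)$. For the given orientation of $W$, its boundary slopes are therefore
\[
r_1=-\frac{2}{5d},\qquad r_2=-\frac1{3d}.
\]
Enlarging a torus by (C1) moves its slope one step along the sequence
\[
\dots,\ -3,\ -2,\ -1,\ -\tfrac12,\ -\tfrac13,\ \dots,
\]
provided that its distance $k_i$ from $r_i$ is at least $3$. The distances are as follows.
\[
\begin{array}{c|cc}
 & \text{slope }-l,\ l\ge1 & \text{slope }-1/j,\ j\ge2\\ \hline
k_1 & 5dl-2 & 5d-2j\\
k_2 & 3dl-1 & 3d-j
\end{array}
\]
We claim that no number $k\ge3d-1$ occurs in both rows. Such a number has the form $3dl-1$. It is not of the form $5dl'-2$, as one sees modulo $d$. If it equals $5d-2j$, then it is odd and less than $5d$. The inequality forces $l=1$, but $3d-1$ is even. This proves the claim.

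So as long as $\max(k_1,k_2)\ge3d-1$ we have $k_1\ne k_2$, and (C1) lowers the larger of the two. We end with $k_1,k_2<3d-1$, and by then both tori have reached the slope $-1/2$.

For the opposite orientation the slopes are $r_1=2/(5d)$ and $r_2=1/(3d)$. At slope $-l\le0$ the distances are $k_1=5dl+2$ and $k_2=3dl+1$, which never agree modulo $d$. Unless both slopes are $0$, the larger distance belongs to a torus with $l\ge1$, and (C1) changes its slope to $-l+1$. So both tori reach the slope $0$.

In either case, (C2) finishes the proof.
\end{proof}

\section{A Liouville domain from three periodic orbits}\label{sec:X}

We now construct the domain $X$ of Theorem \ref{thm:X}. We start from the torus bundle domain of Geiges and Mitsumatsu \cite{Ge,Mit}, remove the Lagrangian annuli over three periodic orbits (these annuli are studied in \cite{CLMM}), and glue the result to $T^*T^2$.

\subsection{The two pieces}
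Let
\[
Q=\begin{pmatrix}1&1\\1&0\end{pmatrix},\qquad A=Q^2=\begin{pmatrix}2&1\\1&1\end{pmatrix},
\]
acting on $T^2=\R^2/\Z^2$. The centralizer of $A$ in $GL_2(\Z)$ is $\{\pm Q^j\}$. The map $A$ has one fixed point and $A^5$ has $121$, so there are $24$ orbits of period $5$. Each has at most four images under the centralizer. We may therefore choose distinct orbits $\cO_1,\cO_2,\cO_3$ of period $5$ such that
\begin{equation}\label{eq:orbits}
B\cO_3\ne\cO_1\quad\text{for every }B\in GL_2(\Z)\text{ commuting with }A.
\end{equation}

Take linear coordinates in which $A(x,y)=(\kappa x,y/\kappa)$ with $\kappa>1$. Let $V$ be the quotient of $T^2\times\{(a,b)\mid a>0\}$ by $(x,y,a,b)\mapsto(\kappa x,y/\kappa,a/\kappa,\kappa b)$, with the Liouville form $\lambda_V=a\,dx+b\,dy$. Put $s=ab$ and $\theta=\log a$. Then $V=\R_s\times M$, where $M$ is the mapping torus of $A$, fibered by $\theta\in\R/(\log\kappa)\Z$. The Liouville field satisfies $ds(Z)=2s$.

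Let $\gamma_i\subset M$ be the suspension of $\cO_i$, and let $N=M\setminus\nu(\gamma_1\cup\gamma_2\cup\gamma_3)$. Near $\R\times\gamma_i$, center $(x,y)$ at a point of $\cO_i$ and put
\[
v=y/a,\qquad \eta=by-ax,\qquad (\eta,v)=(\varrho\cos\phi,\varrho\sin\phi).
\]
For small $\varrho_0$, the functions $(\theta,\eta,s,v)$ are coordinates on three disjoint tubes $\{\varrho\le\varrho_0,\ |s|\le1\}$, where now $\theta\in\R/(5\log\kappa)\Z$. We have $\eta\,d\theta-v\,ds=-x\,da-y\,db$ and $2sv-\eta=ax+by$, so
\begin{equation}\label{eq:tube}
\lambda_V=\eta\,d\theta-v\,ds+d(2sv-\eta).
\end{equation}

The second piece is the cotangent bundle of the torus $\R/(5\log\kappa)\Z\times\R/2\pi\Z$, with base coordinates $(\theta_0,s_0)$. Write its canonical form as $\eta\,d\theta_0-v\,ds_0$, and define $(\varrho,\phi)$ as above. Away from the zero section we use the coordinates
\[
\theta=\theta_0+\sin^2\phi,\qquad s=s_0+\phi+\sin\phi\cos\phi .
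\]
This is the twist that underlies Luttinger surgery; compare \cite{EP}. In the new coordinates the canonical form is still $\eta\,d\theta-v\,ds$. Along a circle in the cotangent fiber over $(0,0)$, the coordinate $s$ winds around once, and its derivative $2\cos^2\phi$ is positive except where $s=\pm\pi/2$.

Let $(s_1,s_2,s_3)=(0,2\pi/3,4\pi/3)$ and $(\sigma_1,\sigma_2,\sigma_3)=(+1,-1,+1)$. We identify the subset $\{0<\varrho\le\varrho_0,\ |s|\le1/2\}$ of the $i$th tube with a subset of $T^*T^2$ by
\begin{equation}\label{eq:glue}
(\theta,\eta,s,v)\longmapsto(\theta,\ \eta,\ s_i+\sigma_is,\ \sigma_iv).
\end{equation}
These three maps have disjoint images and preserve $\eta\,d\theta-v\,ds$.

\subsection{The Liouville form}
Choose $0<2\varrho_1<\varrho_2<\varrho_0$ and nondecreasing functions $\chi_1,\chi_2$ of $\varrho$ as follows. The function $\chi_1$ is $0$ for $\varrho\le2\varrho_1$ and $1$ for $\varrho\ge\varrho_2$. The function $\chi_2$ is $0$ for $\varrho\le\varrho_2$ and $1$ near $\varrho_0$, and satisfies $\varrho\chi_2'\le1/4$. This is possible when $\varrho_2/\varrho_0$ is small. Choose also a smooth function $w(\varrho)\in[1/8,1/4]$, with $w'<0$ where $\chi_1<1/4$, and with $w=1/8$ where $\chi_1\ge1/4$ and outside the tubes.

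Let $P=\{\varrho\le\varrho_1\}\subset T^*T^2$. Let $X$ be the union, along \eqref{eq:glue}, of $P$ and the set $\{|s|\le w\}\setminus\{\varrho<\varrho_1\}\subset V$. Thus
\[
X\cong P\cup\big([-1,1]\times N\big),
\]
where $[-1,1]\times\partial N$ is glued to collars of the three tori $T_i=\{s=s_i\}\subset\partial P$. In particular $\chi(X)=0$. Define $\lambda$ to be the canonical form on $P$, to be $\lambda_V$ outside the tubes, and to be
\[
\lambda=\eta\,d\theta-v\,ds+d(2\chi_1sv-\chi_2\eta)
\]
in the tubes. By \eqref{eq:tube}, $\lambda$ is smooth and $d\lambda$ is symplectic.

\begin{lemma}\label{lem:liouville}
After rounding corners, $(X,\lambda)$ is a Liouville domain.
\end{lemma}

\begin{proof}
The Liouville field points outward along $\partial P$, and along $\{|s|=w\}$ outside the tubes. In the tubes $d\lambda=d\eta\wedge d\theta+ds\wedge dv$, which gives
\[
ds(Z)=2s\Big(\chi_1+\chi_1'\frac{v^2}{\varrho}\Big)-\chi_2'\frac{\eta v}{\varrho},\qquad
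d\varrho(Z)=\frac{\eta^2+(1-2\chi_1)v^2}{\varrho}.
\]
We must show that $\operatorname{sign}(s)\,ds(Z)-w'\,d\varrho(Z)>0$ on $\{|s|=w\}$.

Where $\chi_1<1/4$, the first term is nonnegative and the second is positive. Elsewhere $w'=0$ and $|s|=1/8$. There the first term is at least $1/16$ if $\varrho\le\varrho_2$, and at least $1/4-\varrho\chi_2'/2\ge1/8$ if $\varrho\ge\varrho_2$. Since $Z$ points outward along both faces at each corner, the corners can be rounded transversely to $Z$, and we do so invariantly in $\theta$.
\end{proof}

\subsection{The boundary}\label{subsec:boundary}
The boundary $Y=\partial X$ consists of $N_\pm=\{\pm1\}\times N$ and the three thickened tori into which the collars of the $T_i$ cut $\partial P$. The function $\theta$ defines a fibration $Y\to\R/(\log\kappa)\Z$. It extends continuously over $X$, because on $\partial P$ it is homotopic to $\theta_0$. So the fiber $\Sigma$ is null-homologous in $X$.

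The fiber is the union of two surfaces $F_\pm\subset N_\pm$ and fifteen annuli. Each $F_\pm$ is $T^2$ with holes at the points of $\cO_1\cup\cO_2\cup\cO_3$. By the choice of the signs $\sigma_i$, the annuli come in three families of five, which join
\begin{itemize}
\item the holes $\cO_1$ of $F_+$ to the holes $\cO_2$ of $F_+$;
\item the holes $\cO_2$ of $F_-$ to the holes $\cO_3$ of $F_-$;
\item the holes $\cO_3$ of $F_+$ to the holes $\cO_1$ of $F_-$.
\end{itemize}
In particular $\Sigma$ is connected, and Theorem \ref{thm:X}(1) holds. The monodromy $\Phi$ permutes each family cyclically. Up to isotopy it acts on both $F_+$ and $F_-$ as $A$.

\subsection{Cancelling the $3$-handle}

\begin{proof}[Proof of Theorem \ref{thm:X}(2)]
The manifold $P=T^2\times D^2$ is a $2$-handlebody with one $2$-handle, whose cocore is the cotangent fiber over $(0,0)$. Its belt circle $\delta$ meets each $T_i$ once, transversely.

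Choose a handle decomposition of $N$ relative to $\partial N$ with no $0$-handles and one $3$-handle. Arrange that the $1$- and $2$-handles miss the three points $\delta\cap T_i$. Multiplying by $[-1,1]$, we obtain $X$ from $P$ by attaching $1$- and $2$-handles away from $\delta$, and then one $3$-handle. Let $X_2$ be the manifold before the last attachment, and let $S\subset\partial X_2$ be the attaching sphere. Since $S$ is obtained from $T_1\cup T_2\cup T_3$ by surgeries, it meets $\delta$ in three points, with signs $+,-,+$.

Let $\beta\subset\delta$ be the arc between the first two points. Both of its ends approach $S$ from the same side. Join its endpoints by an arc $\beta'\subset S$ which misses the third point. Let $K\subset\partial X_2\setminus S$ be the knot $\beta\cup\beta'$, pushed off $S$ to that side. We also regard $K$ as a knot in $Y$.

We can position $K$ so that it cobounds with $\beta\cup\beta'$ a thin annulus, which meets $\delta\cup S$ only in $\beta\cup\beta'$. Twisting this annulus around $\beta$ changes the framing it induces on $K$ by any desired integer. It does not change the isotopy class of $K$ in $\partial X_2\setminus S$. Given a framing, choose the annulus accordingly, and attach the $2$-handle along $K$ before the $3$-handle.

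The annulus and a parallel copy of the core now form a disk bounded by $\beta\cup\beta'$, with interior disjoint from $\delta\cup S$. An isotopy across this disk leaves a single point of $\delta\cap S$. All the other handles were attached away from $\delta$, so the $3$-handle cancels the $2$-handle of $P$. Only handles of index at most $2$ remain.
\end{proof}

\section{Monodromy and handlebodies}\label{sec:monodromy}

Theorem \ref{thm:X}(3) is the combination of the two results in this section.

\subsection{From $2$-handlebodies to extensions}
For $0$-surgeries on fibered knots, the next statement is contained in the theorem of Casson and Gordon \cite{CG}.

\begin{lemma}\label{lem:CG}
Let $X'$ be a $2$-handlebody with $\chi(X')=0$. Suppose that $\partial X'$ fibers over $S^1$, with a connected fiber $\Sigma$ of genus $g\geq 1$ which is null-homologous in $X'$. Then the monodromy extends over a $3$-dimensional handlebody bounded by $\Sigma$.
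\end{lemma}

\begin{proof}
By duality, the class of the fibration extends to an epimorphism $\pi_1(X')\to\Z$. Let $G$ be its kernel. Since $X'$ is a $2$-handlebody, $\pi_1(\partial X')\to\pi_1(X')$ is onto. Hence $\pi_1(\Sigma)\to G$ is onto, and its kernel is invariant under the monodromy.

Since $\chi(X')=0$, the group $\pi_1(X')$ has a presentation of deficiency $1$. In such a group, a finitely generated normal subgroup with quotient $\Z$ is free. This is a theorem of Kochloukova \cite{Ko}; see \cite[Corollary 4.3.1]{Hi} and \cite{Bi}. So $G$ is free.

To find its rank, let $\widetilde X$ be the infinite cyclic cover, and use rational coefficients. As $X'$ is homotopy equivalent to a $2$-complex, $H_2(\widetilde X)$ is a free $\Q[t^{\pm1}]$-module. Its rank is $\chi(X')=0$, because $H_0(\widetilde X)$ and $H_1(\widetilde X)$ are finite dimensional. So $H_2(\widetilde X)=0$, and there is an exact sequence
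\[
0\to H_2(\widetilde X,\partial\widetilde X)\to H_1(\Sigma)\to H_1(\widetilde X)\to0 .
\]
Milnor duality \cite{Mil} applies because $H_*(\widetilde X)$ is finite dimensional, and says that the outer terms are dual. Thus $G$ has rank $g$.

Every epimorphism from $\pi_1(\Sigma)$ to a free group of rank $g$ is induced by the inclusion of $\Sigma$ as the boundary of a handlebody \cite[Lemma 2.2]{LR}. The monodromy preserves the kernel, so it extends over this handlebody by Dehn's lemma.
\end{proof}

\subsection{The monodromy does not extend}

\begin{proposition}\label{prop:noext}
The monodromy $\Phi$ of \S\ref{subsec:boundary} does not extend over any handlebody bounded by $\Sigma$.
\end{proposition}

\begin{proof}
Suppose that it does. If the core of one of the fifteen annuli bounds a disk, then so do all five cores in its family. Cut the handlebody along disjoint disks for all such families. We may isotope $\Phi$ to preserve these disks. Let $H$ be the resulting handlebody which contains $F_+$, and let $\cC\subset\partial H$ be the union of the remaining cores.

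Now $\Phi$ acts on $(H,\cC)$, and no curve of $\cC$ bounds a disk in $H$. The complement of a neighborhood of $\cC$ in $\partial H$ has one or two components. We call them \emph{pieces}, and still denote them by $F_+$ and $F_-$. Each piece is $T^2$ with holes at a finite $A$-invariant set, and $\Phi$ acts on it as $A$.

\smallskip\noindent\textbf{Step 1: each piece $F$ is incompressible.}
Let $\mathcal K=\ker(\pi_1F\to\pi_1H)$, which is $A$-invariant. By repeated use of the loop theorem, $\mathcal K$ is normally generated by finitely many disjoint simple closed curves. We take them to be essential in $F$, and none is parallel to a hole. Their span in $H_1(T^2)$ is $A$-invariant and has rank at most $1$, so it is zero. Hence each curve bounds a disk in $T^2$ containing at least two holes.

Let $\widetilde\cO\subset\Q^2$ be the preimage of the set of holes. Identify $H_1(\R^2\setminus\widetilde\cO)$ with the finitely supported functions $\widetilde\cO\to\Z$. The image $L$ of $\mathcal K$ in this group is $A$-invariant, and is spanned by the indicator functions of the lifted disks.

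Suppose that $\mathcal K\neq1$, and choose $z\ne z'$ in $\widetilde\cO$ lying in an innermost lifted disk. Every element of $L$ takes the same value at $z$ and $z'$, and some element is nonzero there. By invariance the same holds for $A^kz$ and $A^kz'$, so these two points lie in a common lifted disk for every $k$. The lifted disks have bounded diameter, whereas $A^k(z-z')$ is unbounded. This contradiction shows that $\mathcal K=1$. In particular $\cC\neq\emptyset$, and $\partial H$ has genus at least $2$.

\smallskip\noindent\textbf{Step 2: the least number of points in which an essential disk meets $\cC$ is two.}
Let $D$ be an essential disk realizing the minimum $n$. By Step 1, $n\ge1$. The curves $\cC$ cut $\partial D$ into $n$ \emph{sides}, which are essential arcs in the pieces. Let $D'=\Phi^k(D)$. Since $A$ is pseudo-Anosov on each piece, for large $k$ every side of $D'$ has positive geometric intersection number with some side of $D$.

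Put $\partial D$, $\partial D'$, and $\cC$ in pairwise minimal position without triple points, and remove the circles of $D\cap D'$. Take an outermost half-disk of $D'$ cut off by an arc of $D\cap D'$, and suppose it meets $\cC$ in $j$ points. Surgery on $D$ along this half-disk gives two disks, which meet $\cC$ in a total of $n+2j$ points. Both are essential, because there are no bigons. Hence $n+2j\ge2n$, that is, $j\ge n/2$.

There are at least two outermost half-disks in $D'$. So there are exactly two, each with $j=n/2$, and in particular $n$ is even. The rest of $\partial D'$ consists of two arcs, which miss $\cC$ and contain all of $\partial D\cap\partial D'$. Thus at most two sides of $D'$ meet $\partial D$. Since every side does, $n=2$.

\smallskip\noindent\textbf{Step 3: $D$ lies in an invariant $I$-bundle.}
The pieces and the annuli around $\cC$ form a boundary pattern on $H$. By Steps 1 and 2 it is useful in the sense of Johannson, and $D$ is an essential square. The characteristic submanifold theorem \cite[\S\S9--10]{Jo} gives a submanifold of $H$, unique up to isotopy preserving the pattern, with the following properties. Its components are $I$-bundles and fibered solid tori, fibered compatibly with the pattern. Its frontier consists of essential squares and annuli. After an isotopy it contains $D$.

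By uniqueness we may assume that $\Phi$ preserves this submanifold. Its frontier meets each piece in a system of essential arcs and curves which is $A$-invariant up to isotopy. Such a system consists of curves parallel to holes. Let $H_0$ be the component containing $D$. Then $H_0$ contains each piece met by $D$, apart from collars of some holes. So $H_0$ is a $\Phi$-invariant $I$-bundle, and these pieces form its horizontal boundary. The annuli of the pattern crossed by $\partial D$ belong to its vertical boundary.

Let $\iota$ be the involution of the horizontal boundary which exchanges the ends of each fiber. It reverses the orientation of $\partial H$, and it commutes with $\Phi$ up to isotopy. Fill in the holes with marked points, and let $B\in GL_2(\Z)$ be the map induced by $\iota$ on $H_1(T^2)$. Then $B$ commutes with $A$.

\smallskip\noindent\textbf{Step 4: there is no such involution.}
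Suppose first that both sides of $D$ lie in the same piece. Then $\iota$ is an orientation-reversing involution of $T^2$, so $B^2=1$ and $\det B=-1$. The group $\{\pm Q^j\}$ has no such element.

So $D$ has one side in each piece, and $\partial D$ crosses an annulus of the third family. Thus $\iota:F_+\to F_-$ takes a point of $\cO_3$ to a point of $\cO_1$. Lift $\iota$ to a map $\tilde\iota$ of $\R^2$. Since $\iota A$ and $A\iota$ are isotopic relative to the marked points, there is $u\in\Z^2$ with $\tilde\iota(Az)=A\tilde\iota(z)+u$ for every lifted marked point $z$. The function $e(z)=\tilde\iota(z)-Bz$ is bounded, and at these points it satisfies
\[
e(Az)=Ae(z)+u .
\]
The only bounded bi-infinite orbit of the affine map $e\mapsto Ae+u$ is its fixed point. This point lies in $\Z^2$, because $\det(1-A)=-1$. Hence $\iota$ agrees with $B$ on the marked points of $T^2$. It follows that $B\cO_3=\cO_1$, which contradicts \eqref{eq:orbits}.
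\end{proof}

This completes the proof of Theorem \ref{thm:X}.

\section{Liouville handlebodies}\label{sec:proof}

\subsection{Proof of Theorem \ref{thm:main}}
Take $X$ and $K$ from Theorem \ref{thm:X}, and fix a framing of $K$. Any link in a contact $3$-manifold has a Legendrian approximation, and stabilization lowers contact framings by one. So all sufficiently negative framings are realized by Weinstein $2$-handles. In particular, for large odd $d$ the cabled pair of order $d$ along $K$ can be attached as a pair of Weinstein handles. Fix such a $d$.

Let $W_0$ be $X$ together with only the handle along $K$. It is a $2$-handlebody, and we may assume that it has one $0$-handle. Choose a link $L\subset\partial W_0$ with one component for each $1$-handle, passing once over that $1$-handle and missing the others. Attaching $2$-handles along $L$, with any framings, cancels all the $1$-handles. Isotope $L$ into $Y\setminus\nu(K)$, where $\nu(K)$ is large enough to contain the cable $C$.

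Let $W$ be obtained from $X$ by attaching the cabled pair along $K$, and then cabled pairs along the components of $L$. We take the orders of the latter so large that they too consist of Weinstein handles. Then $W$ is a Liouville domain, and it is diffeomorphic to $B^4$ with $2$-handles attached. Adding further components to $L$ increases $b_2(W)$, so we obtain infinitely many manifolds.

Suppose that $W$ admits a Stein structure, with either orientation. The contact structure on $\partial W$ is then fillable, hence tight. Let $D_1,\dots,D_m$ be the cocores of all the handles we attached to $X$, so that their exterior is $X$. By Proposition \ref{prop:cable} we may assume that they are thick. Let $D_i'$ be the disks given by Theorem \ref{thm:thick}, and let $X'$ be their exterior, which is a $2$-handlebody. Since $D_i'$ and $D_i$ have the same framed boundary, $\partial X'$ is identified with $Y$. Also,
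\[
\chi(X')=\chi(W)-m=\chi(X)=0 .
\]

Isotope $\Sigma\subset\partial X$ so that it consists of a surface in $\partial W$ together with parallel copies of the $D_i$. The corresponding surface in $\partial X'$ is obtained by replacing these with parallel copies of the $D_i'$. Since $[D_i'-D_i]=0$, the two surfaces have the same class in $H_2(W)$, and this class is zero by Theorem \ref{thm:X}(1). The map $H_2(X')\to H_2(W)$ is injective, because $W$ is obtained from $X'$ by attaching $2$-handles. So $\Sigma$ is null-homologous in $X'$. This contradicts Theorem \ref{thm:X}(3). \qed

\subsection{Questions}
Our examples have $b_2>0$, and the argument uses the smooth disks in $W$ in an essential way. It therefore leaves the following questions open.

\begin{question}
Is there a contractible $2$-handlebody which admits a Liouville structure but no Stein structure?
\end{question}

\begin{question}
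Is there a contact $3$-manifold which has a Liouville filling by a $2$-handlebody, but has no Stein filling of any diffeomorphism type?
\end{question}

\noindent Finally, the interior of every $2$-handlebody is homeomorphic to a Stein surface \cite{Go}. We do not know whether the interiors of the manifolds in Theorem \ref{thm:main} are diffeomorphic to Stein surfaces.

\end{document}
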